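# Modularity in partial weight one, and the Hasse–Weil conjecture for four-point cyclic covers and Mumford fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove modularity lifting and potential modularity theorems for two-dimensional Galois representations over totally real fields whose Hodge–Tate weights are equal at some places and distinct at others. We deduce meromorphic continuation, and the functional equation up to finitely many Euler factors, for two classes of varieties over any totally real field. These are all curves $y^N=f(x)$ with at most four branch points, and all abelian fourfolds of Mumford type.

## 1. Introduction

Li, Liu and Long [LLL] prove potential automorphy for certain motives with repeated Hodge–Tate weights. Their idea has three steps:

1. Cut the motive into two-dimensional pieces using its symmetries.
2. Descend each piece projectively to a totally real field, and lift it by Tate's theorem.
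3. Apply a rank two automorphy theorem at a prime with large residual image.

The last step requires each piece to have distinct Hodge–Tate weights, and this often fails. For $y^5=\text{cubic}$, a piece has weights $\{0,1\}$ at some embeddings and equal weights at others. It should correspond to a Hilbert modular form of weight $(2,1)$. We supply the missing theorem, which is the case of *partial weight one* in the Fontaine–Mazur–Langlands conjecture, under the hypotheses below. We then carry out the strategy in this setting.

### Previously known results

Over totally real fields, modularity lifting and potential modularity are known in two situations. One is when all weights are at least $2$ (Taylor [Ta], Kisin [Ki3], Hu–Tan [HT], Barnet-Lamb–Gee–Geraghty–Taylor [BLGGT]). The other is when all weights equal $1$ (Buzzard–Taylor [BT], Pilloni–Stroh [PS], Sasaki [Sa], and others).

In partial weight one, Jarvis [Ja] attached Galois representations to eigenforms. Moy–Specter [MS] found a non-CM eigenform by computation, and Diamond–Sasaki [DS] studied modularity modulo $p$. I know of no earlier general modularity theorem in characteristic zero for these weights.

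The Hasse–Weil conjecture is classical for abelian varieties with potential complex multiplication, hence for cyclic covers of the line with three branch points. Over totally real fields, Boxer–Calegari–Gee–Pilloni [BCGP] proved it for genus two curves and abelian surfaces. Gu [Gu] proved it for K3 surfaces of Picard rank at least $17$. Motives with regular two-dimensional pieces, including some four-point covers, are treated in [LLL].

### New results

Call $r:G_F\to \mathrm{PGL}_2(\overline{\mathbb Q}_p)$ *modular of weight* $k$ if there is a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_2(\mathbb A_F)$, holomorphic of weight $k$, whose projective Satake parameter is $r(\mathrm{Frob}_{\mathfrak q})^{ss}$ for almost all $\mathfrak q$. The entries of $k$ may have different parities.

**Theorem A.** *Let $F$ be totally real and let $p\ge7$ split completely in $F$. Let $r:G_F\to\mathrm{PGL}_2(\overline{\mathbb Q}_p)$ be continuous and unramified almost everywhere. Assume:*

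- *(a) $r$ is totally odd: $r(c)\ne1$ for every complex conjugation $c$.*
- *(b) The reduction $\bar r$ has non-solvable image.*
- *(c) For each $v\mid p$, $r|_{G_{F_v}}$ lifts to a crystalline representation with Hodge–Tate weights $\{0,k_v-1\}$, where $k_v\geq 1$. When $k_v=1$, this unramified lift has distinct Frobenius eigenvalues.*
- *(d) Some $k_v$ exceeds $1$, and those exceeding $1$ have the same parity.*

*If $\bar r$ comes from a Hilbert eigenform of cohomological weight, then $r$ is modular of weight $k$. In any case, $r$ becomes modular over a totally real Galois extension of $F$.*

The eigenvalues in (c) may be congruent modulo the maximal ideal. This is what makes the following applications unconditional.

A *compatible system* will mean a weakly compatible system $(V_\lambda)$ as in [BLGGT, §5.1], with one further property. For $w$ outside the bad set and of the same residue characteristic as $\lambda$, the linearised crystalline Frobenius has the common characteristic polynomial $Q_w$. The system is *strongly irreducible* if it is irreducible on every open subgroup.

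**Theorem B.** *Let $K$ be totally real or CM, with maximal totally real subfield $F$. Let $(V_\lambda)$ be a strongly irreducible rank two compatible system of $G_K$ whose projectivisations extend to totally odd representations of $G_F$. Suppose that the differences of the two Hodge–Tate weights are not all zero, and that the nonzero differences have the same parity. Then the system is potentially automorphic, and its partial $L$-functions are meromorphic on $\mathbb C$.*

The parity condition is automatic when $K=F$.

For an abelian variety $A$ of dimension $g$ over a number field $F_0$, put
$$\Lambda(s)=\Gamma_{\mathbb C}(s)^{g[F_0:\mathbb Q]}L(H^1(A),s).$$
Say that *Hasse–Weil holds for $A$* if $\Lambda$ is meromorphic on $\mathbb C$ and $\Lambda(s)/\Lambda(2-s)$ is a product, over finitely many primes $\ell$, of nonzero rational functions of $\ell^{-s}$. As in [BCGP, Conjecture 1.1.1], this leaves the bad factors unspecified. We do not identify them, and we do not prove holomorphy.

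**Theorem C.** *Let $F_0$ be totally real. Hasse–Weil holds for the following abelian varieties $A/F_0$.*

1. *Those for which $\mathrm{End}^0(A_{\overline F_0})$ contains a Galois-stable CM field $E$ of degree $\dim A$, on which every complex conjugation of $G_{F_0}$ acts as complex conjugation.*
2. *Jacobians of geometrically irreducible curves $y^N=f(x)$, with $f\in F_0[x]$, for which $x$ has at most four branch points in $\mathbb P^1(\overline F_0)$.*
3. *Fourfolds of Mumford type, meaning that $\mathrm{End}(A_{\mathbb C})=\mathbb Z$ and the Hodge group is not $\mathrm{Sp}_8$.*

Part 2 has no restriction on the genus. It includes $y^N=\text{cubic}$ and the hypergeometric curves $y^N=x^a(1-x)^b(1-tx)^c$ for all $N$. The recent preprint [X], which I could not consult, treats some atypical abelian fourfolds and may overlap with Theorem C in dimension four.

### Method

We approximate $r$ by representations of regular weight, using the dimension and finiteness argument of Khare–Wintenberger [KW]. We then form the Buzzard–Taylor combination [BT] of the limiting $p$-adic forms.

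In place of analytic continuation, we use the fact that in weight one the operator $T_v$ strictly increases pole orders along the supersingular divisor. An eigenform therefore has no poles. This is a $p$-adic analogue of Schaeffer's Hecke stability [Sc]. Related local estimates occur in Boxer–Pilloni [BP].

## 2. Conventions and quoted results

Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Frobenius elements are geometric, and $\mathrm{Art}$ sends uniformisers to them. The cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$. On $\mathbb Q_p^\times$ we have $\epsilon(\mathrm{Art}(p^nu))=u$ for units $u$. Brackets $\langle\cdot\rangle$ denote the projection $\mathbb Z_p^\times\to1+p\mathbb Z_p$. We write $\mathcal O$ for the integers of a sufficiently large finite extension of $\mathbb Q_p$.

When $p$ splits completely in $F$, the places $v\mid p$ correspond to the real embeddings $\sigma_v$. For totally positive $\xi$, the symbol $\xi^a$ means $\prod_v\sigma_v(\xi)^{a_v}$, with positive real powers. We write $u_v(\xi)\in\mathbb Z_p^\times$ for the unit part of $\xi\in F_v=\mathbb Q_p$.

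Let $F$ be totally real and $p\ge7$. Let $\bar\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ be totally odd and irreducible on $G_{F(\zeta_p)}$. We use three results in regular weight.

**(R1) Finiteness** ([EGPZ, main theorem]; compare [HP, Proposition 8.4]). Fix a de Rham determinant and a finite set $\Sigma$ containing the places above $p$ and the ramified places. For $v\in\Sigma$ prime to $p$, take the reduced $\mathcal O$-flat local lifting ring. For $v\mid p$, take Kisin's ring of lifts with given distinct Hodge–Tate weights that become semistable over a given extension. The resulting global deformation ring is finite over $\mathcal O$.

**(R2) Lifting.** Suppose $\bar\rho$ is modular. A finitely ramified lift that is potentially semistable with distinct Hodge–Tate weights is modular in either of two cases: when $p$ splits completely in $F$ ([Ki3], [HT, Theorem 6.3]), or when all its weights are $\{0,1\}$ ([BD, Théorème 3.2.2]).

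**(R3) Weight two lifts** ([Sn, Theorem 1.1.3]). The representation $\bar\rho$ has a finitely ramified, potentially semistable lift with all weights $\{0,1\}$.

We also use solvable base change and descent, and local–global compatibility for cohomological Hilbert eigenforms, including at $p$ [Sk].

## 3. Hecke-stable $p$-adic forms are classical

In this section $F\ne\mathbb Q$ and $p$ splits completely in $F$. Let $S$ be a set of places above $p$, and let $k$ be a weight with $k_v=1$ for $v\in S$.

### 3.1. Standard facts

We follow [Ka, §1] and [AG]. Fix $N\ge4$ prime to $p$. For each fractional ideal $\mathfrak b$, let $X_{\mathfrak b}/\mathbb Z_p$ classify $\mathfrak b^{-1}$-polarised Hilbert–Blumenthal abelian varieties with $\mu_N$-level structure. It is smooth with geometrically connected fibres.

Let $X=\coprod_{\mathfrak b}X_{\mathfrak b}$, the union being over *all* fractional ideals. The Hodge bundle is a sum of line bundles $\omega_v$, and we put $\omega^k=\bigotimes_v\omega_v^{k_v}$. No parity condition is needed.

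Evaluation on the Tate object $(\mathbb G_m\otimes\mathfrak d^{-1})/q^{\mathfrak b}$, where $\mathfrak d$ is the different, gives the $q$-expansion
$$\sum_{\xi\in\mathfrak b}c(\xi,\mathfrak b;f)\,q^\xi .$$
Set $c(\xi,\mathfrak b;f)=0$ for $\xi\notin\mathfrak b$.

The partial Hasse invariants $h_v$ cut out reduced divisors $Z_v$ in the special fibre, with no common components. Let $\mathfrak X$ be the formal completion of $X$ along the complement of $\bigcup_{v\in S}Z_v$. A *$p$-adic form of weight $k$* is a section of $\omega^k$ on $\mathfrak X$.

Over $\mathfrak X$ lies the Igusa tower of embeddings $\mu_{p^\infty}\hookrightarrow A[\mathfrak p_v^\infty]$ for $v\in S$. These embeddings trivialise $\omega_v$ for $v\in S$. Let $\mathcal V$ be the $p$-adically complete space of sections of $\bigotimes_{v\notin S}\omega_v^{k_v}$ on this tower.

The tower is irreducible over each $X_{\mathfrak b}$. Hence the $q$-expansion map on $\mathcal V\otimes\mathcal O$ is injective with torsion-free cokernel, and its image is closed under uniform limits. A classical form of level $\Gamma_1(N\prod_{v\in S}\mathfrak p_v)$ defines an element of $\mathcal V\otimes\mathcal O$ if its $q$-expansions are $\mathcal O$-integral and its weight agrees with $k$ outside $S$.

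A finite idele $z$ with ideal $\mathfrak z$ acts on $\mathcal V$ by
$$(D_zf)(A)=f(A\otimes\mathfrak z^{-1}).$$
Here level structures and differentials are transported using the generator $z^{-1}$ of $\mathfrak z^{-1}\otimes\widehat{\mathbb Z}$. This action is continuous. The $p$-adic forms of weight $k$ are exactly the $f\in\mathcal V$ such that
$$D_uf=u^{-1}f\qquad(u\in\mathcal O_{F_v}^\times,\ v\in S).\tag{1}$$

### 3.2. The operator $T_v$

Fix $v\in S$ and write $\mathfrak p=\mathfrak p_v$. Let $Y$ classify points $A$ of $X$ together with a subgroup $C\subset A[\mathfrak p]$ of order $p$. Let $\mathrm{pr}_1,\mathrm{pr}_2:Y\to X$ be given by $A$ and $A/C$, and let $\phi:A\to A/C$ be the isogeny.

The group $A[\mathfrak p^\infty]$ has dimension one and height two. By Serre–Tate theory, $Y$ therefore has the local structure of the modular curve $X_0(p)$ times a smooth factor [KM, Chapter 13]. Explicitly:

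- Both projections are finite flat of degree $p+1$. A point of $Z_v$ has exactly one preimage under each.
- The special fibre is the union of two smooth schemes $Y^c$ and $Y^e$, crossing transversally above $Z_v$.
- On $Y^c$, the isogeny $\phi$ is Frobenius on $A[\mathfrak p^\infty]$, and $\mathrm{pr}_1$ is an isomorphism. On $Y^e$, the map $\mathrm{pr}_1$ is purely inseparable of degree $p$.
- Along the crossing, $\mathrm{pr}_1^*h_v$ vanishes to orders $(1,p)$ on $(Y^c,Y^e)$, and $\mathrm{pr}_2^*h_v$ vanishes to orders $(p,1)$.

Define
$$T_vf=p^{-1}\,\mathrm{Tr}_{\mathrm{pr}_1}\bigl(\phi^*\mathrm{pr}_2^*f\bigr).$$
This operator is integral. Indeed, for any local section $b$ of $\mathrm{pr}_{1*}\mathrm{pr}_2^*\omega^k$, the trace of $\phi^*b$ vanishes at the generic points of the special fibre: $\phi^*$ vanishes on $Y^c$, and the trace from $Y^e$ is zero.

On the Tate object, the $p$ étale subgroups and the multiplicative subgroup give the two terms of the usual formula
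$$c(\xi,\mathfrak b;T_vf)=c(\xi,\mathfrak p^{-1}\mathfrak b;f)+c(\xi,\mathfrak p\mathfrak b;D_{p_v}f)\qquad(\xi\in\mathfrak b).\tag{2}$$
Here $p_v$ is the idele equal to $p$ at $v$ and $1$ elsewhere. The customary factor $p^{k_v-1}$ in the second term equals $1$.

### 3.3. Classicality

Modulo $p^{n+1}$, the section $h_v^{p^n}$ has a canonical lift. A set of $p$-adic forms has *bounded poles* if, for each $n$, a single power of $\prod_{v\in S}h_v^{p^n}$ makes all of them regular on $X$ modulo $p^{n+1}$.

**Proposition 3.1.** *Let $\mathcal L$ be a $\mathbb Z_p$-module of $p$-adic forms of weight $k$ with bounded poles. If $\mathcal L$ is stable under $T_v$ for every $v\in S$, then $\mathcal L\subset H^0(X,\omega^k)$.*

*Proof.* We show by induction on $n\geq 0$ that every $f\in\mathcal L$ extends to $X$ modulo $p^n$. Assume this for $n$.

Let $P$ be a generic point of $Z_v$, with $v\in S$. Its local ring $\mathcal O_P$ in $X$ is regular, with parameters $p$ and a lift $h$ of a local equation of $Z_v$. Trivialise $\omega^k$ at $P$ and write
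$$f\equiv f_0+p^nf_1\pmod{p^{n+1}},\qquad f_0\in\mathcal O_P,\quad f_1\in(\mathcal O_P/p)[1/h].$$
The pole order of $f_1$, taken to be zero if $f_1$ is regular, is independent of the choices. These orders are bounded as $f,v,P$ vary. Let $M$ be their maximum.

Suppose $M\ge1$, and that it is attained by $f$ at $P'\in Z_v$. Write $f\equiv f_0+p^nf_1$ at $P'$. Let $Q\in Y$ be the unique point with $\mathrm{pr}_2(Q)=P'$. Then $P=\mathrm{pr}_1(Q)$ is a generic point of $Z_v$, and $\mathcal O_Q$ is finite free over $\mathcal O_P$.

In local trivialisations, $\phi^*$ is multiplication by some $x\in\mathcal O_Q$. Since $k_v=1$, and $\phi^*$ is invertible on $\omega_w$ for $w\ne v$, the complementary isogeny gives $x'$ with $xx'=p$. On $Y^c$ that isogeny is Verschiebung on the $\mathfrak p$-divisible group, so $x'$ vanishes there to order one.

By §3.2 we have an $\mathcal O_P$-linear map
$$\Theta:\mathcal O_Q\to\mathcal O_P,\qquad \Theta(b)=p^{-1}\mathrm{Tr}(xb).$$
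It satisfies
$$T_vf\equiv\Theta(\mathrm{pr}_2^*f_0)+p^n\,\Theta(\mathrm{pr}_2^*f_1)\pmod{p^{n+1}},$$
and the first term is regular.

Now $(\mathcal O_Q/p)[1/h]=K^c\times K^e$, the product of the function fields of the two branches. On the first factor, $\mathrm{pr}_1$ has degree one and $x/p=1/x'$. Hence $\Theta(g,0)=g/x'$.

The element $\mathrm{pr}_2^*f_1$ has orders $(-pM,-M)$ on the two branches. So $h^M\mathrm{pr}_2^*f_1=(g_c,g_e)$ has orders $(M-pM,\ pM-M)$.

The second order is positive. Thus $(0,g_e)$ lies in $\mathcal O_Q/p$, and $\Theta(0,g_e)$ is regular. On the other hand, $\Theta(g_c,0)$ has order $M-pM-1<0$. Dividing by $h^M$, we find that $\Theta(\mathrm{pr}_2^*f_1)$ has a pole of order exactly $pM+1$. Since $T_vf\in\mathcal L$, this contradicts the maximality of $M$.

So $M=0$. Modulo $p^{n+1}$, each $f$ is then regular in codimension one on a Cohen–Macaulay scheme, and therefore regular everywhere. This completes the induction.

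By Koecher's principle [La], these sections extend modulo every $p^n$ to a proper toroidal compactification of each $X_{\mathfrak b}$. The theorem on formal functions makes them algebraic. ∎

## 4. Approximation by regular weights

Assume (a)–(d) of Theorem A. Let $S=\{v:k_v=1\}$. Choose $m\in\{0,1\}$ with $m\equiv k_v-1\pmod 2$ for all $v\notin S$, and put
$$t_v=\frac{m+1-k_v}{2},\qquad 
\delta_v=\begin{cases}\epsilon^{-t_v}&v\notin S,\\ \langle\epsilon\rangle^{-m/2}&v\in S.\end{cases}$$

**Lemma 4.1.** *There is a finitely ramified, totally odd lift $\rho:G_F\to\mathrm{GL}_2(\mathcal O)$ of $r$ such that $\epsilon^m\det\rho$ has finite order and $\rho|_{G_{F_v}}=\rho_v^0\otimes\delta_v$ for all $v\mid p$. Here $\rho^0_v$ is crystalline with weights $\{0,k_v-1\}$.*

*Proof.* Tate's theorem gives a finitely ramified lift (see [Pa, §2.1]). It is odd by (a). Since $p$ is odd, the pro-$p$ part of $\epsilon^m\det\rho$ has a square root. Twisting by the inverse of this square root gives the condition on the determinant.

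Locally, $\rho$ is the lift in (c) twisted by a character $\delta'_v$. Comparing determinants shows that $\delta'_v/\delta_v$ has finite order on inertia. Remove these inertial characters by one global twist of finite order, and absorb the unramified factors into $\rho_v^0$. ∎

For $v\in S$, let $\alpha_v\ne\beta_v$ be the eigenvalues of $\rho_v^0(\mathrm{Frob}_v)$. Let $\Sigma$ be the set of all places above a finite set of rational primes that includes $2$, $p$ and the primes below those where $\rho$ ramifies. Write $\mathrm{ur}(\gamma)$ for the unramified character sending Frobenius to $\gamma$.

**Proposition 4.2.** *Choose $\gamma_v\in\{\alpha_v,\beta_v\}$ for each $v\in S$. After enlarging $\mathcal O$, there are negative integers $s_n\in(p-1)\mathbb Z$ tending $p$-adically to $m/2$, and representations $\rho_n:G_{F,\Sigma}\to\mathrm{GL}_2(\mathcal O)$ tending uniformly to $\rho$, such that:*

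1. *$\det\rho_n=\det\rho$ and $\bar\rho_n=\bar\rho$.*
2. *For $v\mid p$ outside $S$, the representation $\rho_n|_{G_{F_v}}\otimes\delta_v^{-1}$ is crystalline with weights $\{0,k_v-1\}$. Its crystalline Frobenius polynomial tends to that of $\rho^0_v$.*
3. *For $v\in S$, the representation $\rho_n|_{G_{F_v}}$ contains a character $\epsilon^{-s_n}\mathrm{ur}(\gamma_{n,v})$, and $\gamma_{n,v}\to\gamma_v$.*

*Proof.* All deformations below have determinant $\det\rho$. Let $R_v^\square$ be the local lifting ring.

**Local rings.** For $v\in\Sigma$ prime to $p$, let $R_v$ be the reduced $\mathcal O$-flat quotient of $R_v^\square$. It is equidimensional of dimension $4$ [Ge, Theorem 2.1.6].

For $v\mid p$ outside $S$, let $R_v$ be the crystalline quotient with the weights of $\rho$. It is equidimensional of dimension $5$, and the crystalline Frobenius polynomial has coefficients in $R_v[1/p]$ [Ki2, Theorems 2.5.5 and 3.3.8].

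For $v\in S$, let $\chi_v$ be the universal deformation of the reduction of $\delta_v\,\mathrm{ur}(\gamma_v)$. Its coefficient ring $\Lambda'_v$ is a power series ring over $\mathcal O$ in two variables. Its restriction to inertia is defined over a one-variable subring $\Lambda_v$.

Inside $\mathbb P^1$ over $R_v^\square\widehat\otimes\Lambda'_v$, let $\mathcal G_v$ be the closed subscheme of lines on which $G_{F_v}$ acts by $\chi_v$. Let $\mathrm{Spec}\,R_v$ be its scheme-theoretic image in $\mathrm{Spec}(R_v^\square\widehat\otimes\Lambda'_v)$.

The character $\bar\chi_v^2/\det\bar\rho$ is unramified, so it differs from $\bar\epsilon$. By local duality its $H^2$ vanishes. By the Euler characteristic formula its space of $1$-cocycles has dimension $2$.

Hence at each closed point $\mathcal G_v$ is formally smooth over $\Lambda_v$ of relative dimension $4$. There is one parameter for the line, one for $\chi_v(\mathrm{Art}\,p)$, and two for the cocycle. In particular $\mathcal G_v$ is regular of dimension $6$ and flat over $\Lambda_v$.

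By flatness, $\chi_v^2\ne\det\rho$ at each generic point of $\mathcal G_v$. There the line is determined by the representation and $\chi_v$. So $\mathcal G_v\to\mathrm{Spec}\,R_v$ is proper and birational, and $R_v$ is $\mathcal O$-flat and equidimensional of dimension $6$.

**The dimension bound.** Let $R$ classify deformations of $\bar\rho$ to $G_{F,\Sigma}$, together with characters $\chi_v$ for $v\in S$, subject to the local conditions $R_v$. It is an algebra over $\Lambda=\widehat\bigotimes_{v\in S}\Lambda_v$.

Since $\bar\rho$ is odd and irreducible on $G_{F(\zeta_p)}$, the unrestricted global ring framed at $\Sigma$ has a presentation over $\widehat\bigotimes R_v^\square$ in which the number of generators minus the number of relations is $|\Sigma|-1-[F:\mathbb Q]$ [Ki1, §4.1]. Base change this presentation to $\widehat\bigotimes R_v$ and remove the $4|\Sigma|-1$ framing variables. Every irreducible component of $\mathrm{Spec}\,R$ then has dimension at least
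$$1-[F:\mathbb Q]+\sum_{v\in\Sigma}(\dim R_v-4)=1+|S|=\dim\Lambda .$$

**Finiteness over $\Lambda$.** For a negative $s\in(p-1)\mathbb Z$, let $y_s:\Lambda\to\mathcal O$ be the point at which every $\chi_v$ equals $\epsilon^{-s}$ on inertia.

The fibre of $\mathcal G_v$ at $y_s$ is $\mathcal O$-flat and surjects onto the fibre of $\mathrm{Spec}\,R_v$. So $\overline{\mathbb Q}_p$-points are dense in the latter fibre. These points have weights $s<m-s$. They become ordinary, hence semistable, over $\mathbb Q_p(\zeta_p)$.

The reduced fibre of $R$ at $y_s$ is therefore an algebra over a ring as in (R1). It is generated over that ring by the elements $\chi_v(\mathrm{Art}\,p)$, which are roots of characteristic polynomials. So it is finite over $\mathcal O$. By Nakayama's lemma, $R$ is finite over $\Lambda$.

**Choosing points.** The tuple $(\rho,(\delta_v\mathrm{ur}(\gamma_v))_v)$ is a point $x$ of some irreducible component $\mathrm{Spec}\,R_0$. By the last two steps, $R_0$ is a domain that is finite over $\Lambda$ and contains it.

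Let $B$ be the integral closure of $\Lambda$ in a finite Galois extension of $\mathrm{Frac}\,\Lambda$ containing $R_0$, and let $G$ be the Galois group. Extend $x$ to $B$.

Choose $s_n\to m/2$ as in the statement, so that $y_{s_n}\to x|_\Lambda$. Choose points $x_n:B\to\overline{\mathbb Z}_p$ above $y_{s_n}$. They take values in extensions of $\mathcal O[1/p]$ of degree at most $|G|$, hence in a single finite extension.

By compactness, a subsequence converges to a point above $x|_\Lambda$. The group $G$ acts transitively on such points. After translating the subsequence by one element of $G$, we get $x_n\to x$. These points give the required $\rho_n$. ∎

## 5. Modularity lifting

Keep the notation of §4. Define a character of $(F\otimes\mathbb Q_p)^\times$ by
$$\kappa(\xi)=\prod_{v\notin S}u_v(\xi)^{-t_v}\prod_{v\in S}\langle u_v(\xi)\rangle^{-m/2}.$$
The following is a precise form of the first assertion of Theorem A.

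**Theorem 5.1.** *Suppose $\bar\rho$ is modular. Then there are a unitary cuspidal $\pi$, holomorphic of weight $k$, a modulus $\mathfrak m$ divisible by $p$, and a character $\nu$ of the group of fractional ideals prime to $\mathfrak m$, with the following properties. First,*
$$\nu((\xi))=\xi^{(k-1)/2}\kappa(\xi)^{-1}\qquad(\xi\gg0,\ \xi\equiv1\bmod\mathfrak m).\tag{3}$$
*Second, for almost all $\mathfrak q$ the eigenvalues of $\rho(\mathrm{Frob}_{\mathfrak q})$ are $\nu(\mathfrak q)$ times the Satake parameters of $\pi_{\mathfrak q}$.*

In general $\nu$ is not a Hecke character, since (3) compares real and $p$-adic square roots.

*Proof.* If $S$ is empty, this is (R2) with $\nu(\mathfrak q)=\mathrm N\mathfrak q^{m/2}$. So assume $S$ is nonempty. Then $F\ne\mathbb Q$ by (d).

**Step 1: the approximating forms.** Fix $\gamma=(\gamma_v)$ and take $\rho_n$ from Proposition 4.2. By (R2), $\rho_n$ is modular. Its weight is $k_v$ outside $S$ and $m+1-2s_n$ on $S$.

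Its automorphic representation is unramified at the places above $p$ outside $S$. At $v\in S$ it is a principal series, since the Frobenius slopes differ by more than one. One of the two characters is unramified and the other is at most tamely ramified. The conductors away from $p$ are bounded, because the Swan conductors there depend only on $\bar\rho$.

Let $a_n$ be the multiplicative function on integral ideals with the following Euler factors.

| Prime | $\sum_j a_n(\mathfrak q^j)X^j$ |
|---|---|
| $\mathfrak q\notin\Sigma$ | $\det(1-X\rho_n(\mathrm{Frob}_{\mathfrak q}))^{-1}$ |
| $\mathfrak q\in\Sigma$ prime to $p$ | $1$ |
| $v$ above $p$, outside $S$ | $\det(1-X\varphi)^{-1}$ on $D_{\rm cris}(\rho_n\otimes\delta_v^{-1})$ |
| $v\in S$ | $(1-\gamma_{n,v}X)^{-1}$ |

Define $\kappa_n$ like $\kappa$, with $s_n$ in place of $m/2$. Take the newform of $\rho_n$, delete its Euler factors at the primes of $\Sigma$ away from $p$, and take its ordinary stabilisation at $S$. After scaling each component, we obtain a classical cusp form $f_n$ with
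$$c(\xi,\mathfrak b;f_n)=\kappa_n(\xi)\,a_n(\xi\mathfrak b^{-1})\qquad(0\ll\xi\in\mathfrak b).$$
Its level is $\Gamma_1(N\prod_{v\in S}\mathfrak p_v)$, where $N$ is supported on $\Sigma$ and independent of $n$ and $\gamma$. The coefficients are integral, so $f_n\in\mathcal V\otimes\mathcal O$.

We claim that
$$D_zf_n=(\epsilon^{-1}\det\rho)(\mathrm{Art}\,z)\,\kappa_n(z_p)^{-2}f_n.\tag{4}$$
For $z$ supported outside $\Sigma$, this is the usual relation between the central character and the determinant. For $z\in F^\times$ it follows from
$$c(\xi,\mathfrak b;D_zf_n)=c(z^{-2}\xi,z^{-2}\mathfrak b;f_n),$$
since $\epsilon^{-1}\det\rho$ is totally even. These two kinds of idele generate a dense subgroup, which proves (4).

**Step 2: the limit.** The functions $\kappa_n$ and $a_n$ converge uniformly. So $f_n$ converges to an element $f_\gamma\in\mathcal V\otimes\mathcal O$, with coefficients $\kappa(\xi)a_\gamma(\xi\mathfrak b^{-1})$. The Euler factors of $a_\gamma$ outside $S$ do not depend on $\gamma$.

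For $v\in S$ we have $\det\rho|_{G_{F_v}}=\mathrm{ur}(\alpha_v\beta_v)\langle\epsilon\rangle^{-m}$. The limit of (4) therefore gives
$$D_uf_\gamma=u^{-1}f_\gamma\quad(u\in\mathcal O_{F_v}^\times),\qquad D_{p_v}f_\gamma=\alpha_v\beta_vf_\gamma .$$
By (1), $f_\gamma$ is a $p$-adic form of weight $k$.

**Step 3: classicality.** Let $\gamma'_v$ be the eigenvalue other than $\gamma_v$, and set
$$f=\sum_\gamma\Bigl(\prod_{v\in S}\frac{\gamma_v}{\gamma_v-\gamma'_v}\Bigr)f_\gamma .$$
Its coefficients are $\kappa(\xi)a(\xi\mathfrak b^{-1})$, where $a$ is multiplicative. By partial fractions, the Euler factor of $a$ at $v\in S$ is $(1-\alpha_vX)^{-1}(1-\beta_vX)^{-1}$.

These coefficients are integral, so $f$ is integral by the $q$-expansion principle. This holds even when $\alpha_v-\beta_v$ is not a unit. Formula (2) gives
$$T_vf=(\alpha_v+\beta_v)f\qquad(v\in S).$$

For totally positive $\eta\in F$, rescaling the polarisation identifies $X_{\eta\mathfrak b}$ with $X_{\mathfrak b}$. The corresponding components of $f$ differ by the unit $\kappa(\eta)$. Since the narrow class group is finite, $f$ has bounded poles.

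Expand $f$ in a $\mathbb Z_p$-basis of $\mathcal O$. Its coordinates span a module with bounded poles that is stable under every $T_v$, $v\in S$. By Proposition 3.1, $f$ is classical.

**Step 4: the automorphic representation.** Let $U$ be the group of totally positive units congruent to $1$ modulo $p$. On $U$, the square of the right side of (3) is $\mathrm N(\xi)^m=1$.

By Chevalley's congruence theorem for units, we can choose $\mathfrak m$ so that every totally positive unit congruent to $1$ modulo $\mathfrak m$ lies in $U^2$. Then (3) is a well-defined character of the principal ray. Extend it to all fractional ideals prime to $\mathfrak m$.

The component $g$ of $f$ at $\mathfrak b=\mathcal O_F$ is a holomorphic form for a congruence subgroup of $\mathrm{SL}_2(F)$. It is cuspidal because its weight is not parallel. By Chevalley's theorem again, it extends to an adelic cusp form on $\mathrm{GL}_2$. Decompose this form into vectors in finitely many unitary cuspidal representations $\pi_j$ of weight $k$.

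Write $L(\pi_j,s)=\sum\lambda_j(\mathfrak a)\mathrm N\mathfrak a^{-s}$. After enlarging $\mathfrak m$, the factorisation of Whittaker functions gives constants $c_j$ such that
$$\kappa(\xi)a((\xi))=\xi^{(k-1)/2}\sum_jc_j\lambda_j((\xi))$$
for all integral $\xi\gg0$ with $\xi\equiv1\bmod\mathfrak m$. Thus, on integral ideals prime to $\mathfrak m$,
$$\sum_\chi\chi\cdot(a/\nu)=\sum_{j,\chi}c_j\,\chi\lambda_j,\tag{5}$$
where $\chi$ runs over the narrow ray class characters modulo $\mathfrak m$.

Call two multiplicative functions *equivalent* if almost all their Euler factors agree. Pairwise inequivalent functions are linearly independent on the ideals prime to any modulus. To see this, take a shortest relation, allowing the modulus to vary. Choose a prime power $\mathfrak q^e$, prime to the modulus, at which two of its terms differ. Comparing the relation at $\mathfrak a\mathfrak q^e$ and at $\mathfrak a$, for $\mathfrak a$ prime to $\mathfrak q$, gives a shorter one.

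Restrict (5) to ideals prime to a modulus so large that equivalent terms coincide. The function $a/\nu$ then occurs on the left with positive coefficient. It is therefore equivalent to some $\chi\lambda_j$. Take $\pi=\pi_j\otimes\chi$. ∎

## 6. Potential modularity

The next lemma is Taylor's argument [Ta], with Snowden's method [Sn, §8] for keeping $p$ split.

**Lemma 6.1.** *Let $L/F$ be a finite Galois extension of totally real fields, with $p\ge7$ split completely in $L$. Let $\bar\rho_i:G_L\to\mathrm{GL}_2(\overline{\mathbb F}_p)$ be finitely many totally odd representations with non-solvable image. There is a totally real Galois extension $F'/F$ containing $L$ such that:*

- *$p$ splits completely in $F'$, and each $\bar\rho_i(G_{F'})$ is non-solvable;*
- *each $\bar\rho_i$ is modular over every $F''$ with $L\subset F''\subset F'$ and $F'/F''$ solvable.*

*Proof.* Choose a solvable totally real extension $L_1/L$ over which every $\det\bar\rho_i$ equals $\bar\epsilon$. Choose a CM elliptic curve $E_0/\mathbb Q$ and a prime $\ell>p$ such that $E_0[\ell]$ is absolutely irreducible over $L_1(\zeta_\ell)$. Choose a totally real field $M$ with unramified primes $\mathfrak p\mid p$ and $\mathfrak l\mid\ell$, such that all $\bar\rho_i$ are defined over $\mathcal O_M/\mathfrak p$.

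Let $Y_i/L_1$ classify Hilbert–Blumenthal abelian varieties $B$ for $M$, polarised like $E_0\otimes\mathcal O_M$, together with symplectic isomorphisms
$$B[\mathfrak p]\cong\bar\rho_i,\qquad B[\mathfrak l]\cong E_0[\ell]\otimes\mathcal O_M/\mathfrak l.$$
The variety $Y_i$ is smooth and geometrically connected. Since $\bar\rho_i$ is odd, $E_0\otimes\mathcal O_M$ gives a point at every real place. Enlarge $L_1$ by a solvable totally real extension, linearly disjoint from $L_1(E_0[\ell])$, so that each $Y_i$ also has points at all places above $p$.

Apply Moret-Bailly's theorem [BLGGT, Proposition 3.1.1] to $\mathrm{Res}_{L_1/F}\prod_iY_i$. It gives a totally real Galois extension $F_1/F$, split above $p$, such that each $Y_i$ has a point $B_i$ over $L_1F_1$. We may take $F_1$ linearly disjoint from the field generated by $L_1$, $E_0[\ell]$ and the splitting fields of the $\bar\rho_i$.

The curve $E_0$ is modular over $L_1F_1$ because it has CM. By (R2) at $\ell$, each $B_i$ is modular. Hence each $\bar\rho_i$ is modular over $L_1F_1$.

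Put $F'=LF_1$. Take a weight two lift of $\bar\rho_i$ over $L$, by (R3). It is modular over $L_1F_1$ by (R2). Solvable descent makes it modular over $F'$, and then over each $F''$. ∎

Hypotheses (a)–(d) persist over these fields $F''$. So Lemma 6.1 and Theorem 5.1 complete the **proof of Theorem A**.

### Proof of Theorem B

We first choose $p$. By [ACC, Lemma 7.1.3], for $p$ in a set of density one, every $\bar V_\lambda$ with $\lambda\mid p$ has image containing a conjugate of $\mathrm{SL}_2(\mathbb F_p)$.

By strong irreducibility, the algebraic monodromy group contains $\mathrm{SL}_2$. The discriminant of the characteristic polynomial therefore vanishes identically on none of its components. By Chebotarev's theorem, $Q_w$ has distinct roots outside a set of $w$ of density zero.

We can thus choose $p\ge7$, split completely in $K$ and prime to the bad set, with large residual image and with $Q_w$ separable for all $w\mid p$. Choose $\mathbb C\cong\overline{\mathbb Q}_p$ compatibly with the given complex embedding of the coefficient field. Write $V$ for the resulting $p$-adic representation.

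The extension $r$ of its projectivisation satisfies (a)–(d). In (c), the eigenvalues at a place of weight one are the roots of $Q_w$ divided by a common power of $p$.

Take $F'$ from Lemma 6.1, and let $F'/F''$ be solvable. We show that $V$ is automorphic over $KF''$. To ease notation, write $F$ and $K$ for $F''$ and $KF''$.

Take $\rho,\pi,\nu$ from Theorem 5.1, and write $V=\rho|_{G_K}\otimes\theta$. At $w\mid v\mid p$, let $V$ have weights $\{b_w,b_w+k_v-1\}$. Comparing determinants gives $\theta(\mathrm{Art}_w u)=u^{t_v-b_w}$ for $u$ near $1$.

Define a character of ideals of $K$ by
$$\psi(\mathfrak Q)=\theta(\mathrm{Frob}_{\mathfrak Q})\,\nu(\mathrm N_{K/F}\mathfrak Q).$$
Let $x\in K^\times$ be congruent to $1$ modulo a large modulus, and positive at any real places. Reciprocity gives $\theta((x))=x^b\kappa(\mathrm N_{K/F}x)$, where $x^b$ is the product over the embeddings $w$ of $w(x)^{b_w}$. By (3),
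$$\psi((x))=x^b\,(\mathrm N_{K/F}x)^{(k-1)/2}.$$
The right side is a continuous character of $K_\infty^\times$. So $\psi$ is a Hecke character. The automorphic representation
$$\Pi=\mathrm{BC}_{K/F}(\pi)\otimes\psi$$
matches $V$ at almost all primes. When $K$ is CM, its parameter at the complex place given by $w$ is
$$z^{-b_w}\bar z^{-b_{\bar w}-k_v+1}\ \oplus\ z^{-b_w-k_v+1}\bar z^{-b_{\bar w}}.\tag{6}$$

Return to the original $F$ and $K$. Brauer's theorem gives
$$1=\sum_jn_j\,\mathrm{Ind}_{G_{F_j}}^{G_F}\chi_j,\tag{7}$$
with $n_j\in\mathbb Z$, each $F'/F_j$ solvable, and each $\chi_j$ of finite order. Up to finitely many Euler factors,
$$L(V,s)=\prod_jL(\Pi_j\otimes\chi_j,s)^{n_j},$$
where $\Pi_j$ is the representation constructed above over $KF_j$. The right side is meromorphic. ∎

## 7. Proof of Theorem C

Hasse–Weil is known for abelian varieties with potential CM [Yo], and for elliptic curves over totally real fields (see [BCGP, §1.1]). We exclude these cases.

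### Part 1

Let $K/F_0$ be the field of definition of the elements of $E$. All complex conjugations give the same nontrivial element of $\mathrm{Gal}(K/F_0)\subset\mathrm{Aut}(E)$. So $K$ is CM. Let $F$ be its maximal totally real subfield, and let $E^+$ be that of $E$.

Over $K$ we have
$$H^1(A_{\overline K},\overline{\mathbb Q}_p)=\bigoplus_{\sigma:E\to\overline{\mathbb Q}_p}V_\sigma .$$
The $V_\sigma$ form a rank two compatible system. The crystalline condition holds because an endomorphism of the reduction has the same characteristic polynomial on étale and crystalline cohomology.

The group $\mathrm{Gal}(K/F_0)$ permutes the $\sigma$ freely. Hence $L(H^1(A),s)$ is the product of the $L(V_\sigma,s)$ over a set of orbit representatives. We check the hypotheses of Theorem B.

*Strong irreducibility.* Suppose $V_\sigma$ is reducible on an open subgroup. By Faltings's theorems, the commutant of $E$ in $\mathrm{End}^0(A_{\overline K})$ is then larger than $E$. It contains a commutative semisimple algebra of degree $2\dim A$, so $A$ has potential CM. This was excluded.

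*Descent.* There is a polarisation over $\overline K$ whose Rosati involution is complex conjugation on $E$. Summing its conjugates gives one over $F$. In any realisation of $H^1(A)$, let $\mathfrak u$ be the Lie algebra of $E$-linear endomorphisms that have $E$-trace zero and are skew for this polarisation.

The group $G_F$ acts $E^+$-linearly on the $p$-adic realisation of $\mathfrak u$. Its component at $\sigma|_{E^+}$ is $\mathfrak{sl}(V_\sigma)$. This gives
$$r_\sigma:G_F\to\mathrm{Aut}(\mathfrak{sl}(V_\sigma))=\mathrm{PGL}(V_\sigma),$$
which extends the projectivisation of $V_\sigma$.

*Oddness.* Fix a real place of $F$. The Hodge structure on the Betti realisation of $\mathfrak u$ is not purely of type $(0,0)$. Otherwise the Mumford–Tate group would lie in $E^\times$, and $A$ would have potential CM.

Complex conjugation exchanges the pieces of types $(1,-1)$ and $(-1,1)$. It is thus a nontrivial automorphism of an $E^+$-vector space, and it stays nontrivial under every embedding of $E^+$. So $r_\sigma(c)\ne1$.

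*Weights.* Let $n(\sigma,\tau)\in\{0,1,2\}$ be the multiplicity of the pair of embeddings $(\sigma,\tau)$ in the $E\otimes K$-module $H^0(A_K,\Omega^1)$. It is the multiplicity of the weight $1$ in $V_\sigma$ at $\tau$.

By the previous paragraph, some $n(\sigma,\tau)$ equals $1$. The function $n$ is invariant under simultaneous conjugation, so for every $\sigma$ there is such a $\tau$. The weight differences are therefore $0$ or $1$, and not all $0$.

Theorem B now applies. Since $n(\sigma,\bar\tau)=2-n(\sigma,\tau)$, each character in (6) is $z^{-1}$ or $\bar z^{-1}$. Each contributes the factor $\Gamma_{\mathbb C}(s)$.

Multiply the functional equations of the factors in the Brauer products. Since $\sum_j n_j[F_j:F]=1$, the total gamma factor is $\Gamma_{\mathbb C}(s)^{\dim A\,[F_0:\mathbb Q]}$. Since $H^1(A)^\vee\cong H^1(A)(1)$, the dual factors multiply to $L(H^1(A),2-s)$, up to finitely many Euler factors. This proves Part 1.

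### Part 2

The Jacobian is isogenous over $F_0$ to $\prod_{1<e\mid N}A_e$, where $\mu_N$ acts on $H^1(A_e)$ through characters of exact order $e$. Each such eigenspace has dimension $n_e-2\le2$, where $n_e$ is the number of branch points of $y^e=f(x)$.

- If this dimension is at most one, then $A_e$ is zero or has potential CM.
- If it is two and $e=2$, then $A_e$ is an elliptic curve.
- Otherwise Part 1 applies with $E=\mathbb Q(\zeta_e)$. Indeed, Galois acts on the automorphisms $(x,y)\mapsto(x,\zeta y)$ through its action on $\zeta$.

### Part 3

Write $F=F_0$. By [MZ], the Lie algebra $\mathfrak g$ of the Hodge group is a $\mathbb Q$-simple form of $\mathfrak{sl}_2^3$. It acts on $H=H^1(A)$ by the tensor product of the three standard representations. Its centroid $E$ is a totally real cubic field, and its Hodge numbers are $(1,7,1)$.

Hodge classes on abelian varieties are absolutely Hodge [De] and are compatible with the $p$-adic comparison isomorphism [Bl]. So $G_F$ normalises $\mathfrak g\otimes\mathbb Q_p$ and acts on $E$ by field automorphisms. The kernel of this action cuts out a Galois extension $L/F$ of degree $1$ or $3$, which is therefore totally real.

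The three embeddings $\sigma$ of $E$ give representations $r_\sigma:G_L\to\mathrm{PGL}_2(\overline{\mathbb Q}_p)$. They are totally odd by the argument of Part 1.

The line $\mathrm{Fil}^1\mathfrak g_{\rm dR}$ over $L$ is an $E$-module, so it defines an embedding $j:E\to L$. The adjoint representation of $r_\sigma$ has nonzero Hodge–Tate weights at $\tau$ exactly when $\sigma=\tau\circ j$. Each $\tau$ singles out one $\sigma$, and every $\sigma$ occurs.

*Choice of $p$.* By Faltings, the connected monodromy group is reductive and irreducible on $H$. It lies in $\mathbb G_m\cdot\mathrm{SL}_2^3$. By Goursat's lemma it contains the image of $\mathrm{SL}_2^3$. As before, the Frobenius polynomials of $A$ over $L$ are separable outside a set of density zero.

By Larsen's theorem [Lar, Theorem 3.17], for $p$ in a set of density one, the Galois image in the adjoint group contains the image of a hyperspecial subgroup of the simply connected cover. For such $p$, each $\bar r_\sigma$ has image containing a conjugate of $\mathrm{PSL}_2(\mathbb F_p)$.

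Choose such a $p\ge7$, split completely in $L$, with good reduction and separable Frobenius polynomial at every $v\mid p$.

*The local condition.* Fix $v\mid p$. Two of the $r_\sigma$ have adjoint representation that is crystalline of weight zero at $v$, so they are unramified there. Lift them to unramified representations $W_2$ and $W_3$.

Then $H|_{G_{L_v}}=W_1\otimes W_2\otimes W_3$ for a lift $W_1$ of the remaining one. As a summand of $H\otimes(W_2\otimes W_3)^\vee$, the representation $W_1$ is crystalline with weights $\{0,1\}$. The Frobenius polynomial of $A$ is separable, so $W_2$ and $W_3$ each have distinct eigenvalues. Thus every $r_\sigma$ satisfies (a)–(d), with $m=1$.

*The $L$-function.* Apply Lemma 6.1 to $L/F$ and lifts of the three $\bar r_\sigma$. Take a Brauer relation (7) for $F'/F$. Theorem 5.1 applies to each $r_\sigma$ over each $LF_j$.

The projectivisation of $H$ takes values in $\mathrm{PGL}_2^3\rtimes S_3$. It follows that
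$$H|_{G_{F_j}}\cong W\otimes\theta$$
for a character $\theta$, where $W$ is as follows. If $L\subset F_j$, it is the tensor product of the three lifts from Lemma 4.1. Otherwise it is the tensor induction of one such lift from the cubic extension $LF_j$. Comparing determinants shows that $\theta/\epsilon$ has finite order.

Let $L_j$ be the cubic étale algebra $F_j^3$ or $LF_j$, respectively. Theorem 5.1 gives a cuspidal $\pi_j$ and an ideal character $\nu_j$ over $L_j$. For almost all $\mathfrak q$, the eigenvalues of $W(\mathrm{Frob}_{\mathfrak q})$ are $\nu_j(\mathfrak q\mathcal O_{L_j})$ times the triple product Satake parameters of $\pi_j$.

Above each real place of $F_j$ the weights are $(2,1,1)$, and the corresponding $t_v$ are $(0,\tfrac12,\tfrac12)$. So (3) gives
$$\nu_j(\xi\mathcal O_{L_j})=\mathrm N_{F_j/\mathbb Q}(\xi)^{3/2}$$
on a ray of $F_j$. Hence $\nu_j(\mathfrak q\mathcal O_{L_j})\,\mathrm N\mathfrak q^{-3/2}$ is a ray class character.

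Extend the finite order characters that occur to Hecke characters of $L_j$, and absorb them into $\pi_j$. Up to finitely many Euler factors we obtain
$$L(H|_{G_{F_j}}\otimes\chi_j,s)=L(s-\tfrac12,\pi_j,\text{triple product}).$$

The triple product $L$-function of a cuspidal representation of $\mathrm{GL}_2$ over a cubic étale algebra is meromorphic and satisfies a functional equation. Its finite local $\gamma$-factors are rational functions, and its archimedean factors are those given by the local Langlands correspondence [PSR, Sh]. In weight $(2,1,1)$, after our shift, the archimedean factor is $\Gamma_{\mathbb C}(s)^4$ at each real place. Taking the Brauer product as in Part 1 completes the proof. ∎
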